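\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\Z{\mathbb{Z}}\def\R{\mathbb{R}}\def\C{\mathbb{C}}\def\N{\mathbb{N}}
\def\T{\mathbb{T}}\def\bL{\mathbb{L}}
\def\cA{\mathcal{A}}\def\cC{\mathcal{C}}\def\cE{\mathcal{E}}
\def\cG{\mathcal{G}}\def\cJ{\mathcal{J}}\def\cL{\mathcal{L}}
\def\fA{\mathfrak{A}}\def\fB{\mathfrak{B}}\def\bS{\mathbf{S}}
\def\ua{\uparrow}\def\da{\downarrow}
\def\La{\Lambda}\def\la{\lambda}\def\eps{\varepsilon}
\def\<{\langle}\def\>{\rangle}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{Absence of Superconductivity\\ in the Half-Filled Repulsive Hubbard Model}
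\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
For the half-filled repulsive Hubbard model on a periodic bipartite lattice, such as the copper-oxide or the hypercubic lattice, we prove that no periodic equilibrium state has long-range order of a charged local observable. This holds in every dimension, for every positive coupling and at every temperature including zero. Condensation of Cooper pairs of any symmetry and any momentum is thereby excluded, $d$-wave pairs in particular, and the ground-state condensate density must tend to zero with the doping. The proof shows that each equilibrium state separately inherits the positivity of the auxiliary-field representation.
\end{abstract}

\section{Introduction}
\subsection{Introductory remarks}
The copper oxides become superconducting only after they are doped. Correspondingly, the repulsive Hubbard model on a bipartite lattice is expected not to superconduct at half filling. At very strong coupling the Mott gap explains this. At weak and intermediate coupling the matter is less clear. The system need not have a gap, and $d$-wave superconducting states at exactly half filling have been proposed for closely related models (\cite{La}, \cite{Zh}).

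Here we prove the expected statement for all positive couplings, all temperatures and all dimensions. It holds for every periodic equilibrium state and for every local order parameter that carries electric charge. The precise result is given in Subsection \ref{subsec_main}.

Earlier rigorous results restrict the coupling, the dimension or the type of pair. Kashima \cite{K} proved exponential decay of $s$-, extended $s$- and $d$-wave pairing correlations on the copper-oxide (CuO) lattice, at any filling, if $|U|\le c\,\beta^{-1}\min\{1,\beta^{-16}\}$. He pointed out that the flat band of the half-filled model obstructs the usual infrared analysis. Weak-coupling expansions reach exponentially low temperatures on the square lattice (\cite{BGM}, \cite{R}) and zero temperature on the honeycomb lattice (\cite{GM}). The bounds of Koma and Tasaki \cite{KT} allow any coupling, but need $d\le2$ and positive temperature. At half filling, Kubo and Kishi \cite{KK} used Lieb's spin reflection positivity \cite{L} to exclude \emph{on-site} pairing at every $U>0$. A commutator identity relates extended $s$-wave pairing to on-site pairing (\cite{Z}). No such identity is available for $d$-wave pairs. We know of no earlier theorem that excludes $d$-wave order at all $U>0$, either in the ground state of the square lattice or at low temperatures in three dimensions.

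The closest idea comes from gauge theory. Vafa and Witten \cite{VW} argued that a positive fermion determinant and a non-zero fermion mass together forbid the breaking of vector-like symmetries. In the half-filled Hubbard model the determinant is positive (\cite{H}), and a staggered magnetic field acts as the mass. The recent Lee--Yang theorems \cite{RMZT}, \cite{M} also concern such a field. However, sending the field to zero gives information only on the phases which it selects. A superconducting phase could coexist with these at zero field and never be selected. Ruling out this possibility is the main task of this paper. It needs the strict positivity of the interaction, without which the theorem is false (Remark \ref{rem_necessary}).

The proof has three parts. First, we derive a family of inequalities for products of a fermion determinant and its complex conjugate. They express, in the spirit of \cite{VW} and of Yang \cite{Y}, that a Slater determinant has no off-diagonal long-range order. Secondly, we show that every particle-number and $S^z$ conserving local observable can be read off, to any accuracy, from the auxiliary field which decouples the interaction. Thirdly, we use this to imitate a small perturbation of the Hamiltonian by a \emph{non-negative} reweighting of the auxiliary field. An estimate on the free energy then carries the inequalities over to every equilibrium state. The method gives no rate of decay, and it makes no claim at a fixed finite doping.

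The model and the results are stated in the next two subsections. Section \ref{sec_formulation} sets up the auxiliary-field expansion. Section \ref{sec_prelim} contains the first two parts of the argument. Section \ref{sec_proof} contains the third part and completes the proofs. Appendix \ref{app_doping} treats ground states with a prescribed particle number.

\subsection{The Hubbard model on a bipartite lattice}\label{subsec_model}
Let $d\in\N$, let $\mathcal U$ be a finite set (the unit cell), and put $\bL:=\mathcal U\times\Z^d$. Let $\fA$ be the CAR algebra generated by $\psi_{x\sigma}$ $(x\in\bL,\ \sigma\in\{\ua,\da\})$. We write $\fA(X)$ for the subalgebra of a finite set $X\subset\bL$, and $\tau_z$ for the translation by $z\in\Z^d$. Set $n_{x\sigma}:=\psi_{x\sigma}^*\psi_{x\sigma}$ and $n_x:=n_{x\ua}+n_{x\da}$. The Hamiltonian is
\begin{equation}\label{eq_H}
H:=\sum_{x,y,\sigma}t_{xy}\psi_{x\sigma}^*\psi_{y\sigma}+\sum_xb_x(n_{x\ua}-n_{x\da})
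+\frac12\sum_{x,y}W_{xy}(n_x-1)(n_y-1).
\end{equation}
We assume the following throughout.
\begin{enumerate}[(H1)]
\item The matrix $t$ is Hermitian, $W$ is real symmetric and $b$ is real. All are translation invariant, and $t$, $W$ have finite range.
\item There are translation invariant signs $\epsilon_x=\pm1$ such that $t_{xy}=0$ if $\epsilon_x=\epsilon_y$. The graph on $\bL$ with the edges $\{t_{xy}\ne0\}$ is connected.
\item $W\ge w$ as an operator on $\ell^2(\bL)$, for some $w>0$.
\end{enumerate}
The half-filled Hubbard model is the case $W_{xy}=U_x\delta_{xy}$ with all $U_x>0$. Hypercubic lattices (with a doubled cell), the honeycomb lattice and the CuO lattice are included. On the CuO lattice, with couplings $U_c,U_o>0$ on the copper and oxygen sites, one may add a copper--oxygen interaction $U_{co}$ with $8U_{co}^2<U_cU_o$.

Let $\Gamma_L:=\{0,\dots,L-1\}^d$ and $\La_L:=\mathcal U\times\Gamma_L$. Let $H_L$ be \eqref{eq_H} with all sums restricted to $\La_L$. For $\beta\in(0,\infty]$ and a state $\rho$ on $\fA(\La_L)$ with von Neumann entropy $S(\rho)$, set
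$$F_L(\rho):=\rho(H_L)-\beta^{-1}S(\rho),\qquad F_L^{\min}:=\min_\rho F_L(\rho).$$
We use the following standard facts on translation invariant states $\omega$ of $\fA$ (see \cite{AM}, \cite{BP}). The free energy density $\varphi(\omega):=\lim_LL^{-d}F_L(\omega)$ exists. It is affine and weak-$*$ lower semicontinuous, and its minimum is $\lim_LL^{-d}F_L^{\min}$. An extreme translation invariant state is ergodic, that is,
\begin{equation}\label{eq_ergodic}
\lim_{L\to\infty}\omega\Big(\Big|L^{-d}\sum_{z\in\Gamma_L}\tau_z(A)-\omega(A)\Big|^2\Big)=0\qquad(A\in\fA),
\end{equation}
where $|B|^2:=B^*B$.

The minimizers of $\varphi$ are the \emph{equilibrium states}, and $\cE_\beta$ denotes the set of them. For $\beta=\infty$ they are the translation invariant ground states. The set $\cE_\beta$ is a compact face of the set of invariant states, so its extreme points are ergodic. Since the unit cell can be enlarged at will, states of any period are covered.

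\subsection{Absence of pair condensation}\label{subsec_main}
A local operator $O$ has \emph{charge} $q\in\Z$ if the gauge transformation $\psi_{x\sigma}\mapsto e^{i\theta}\psi_{x\sigma}$ maps it to $e^{iq\theta}O$. Every pair operator $\sum\phi(x\sigma,y\sigma')\psi_{x\sigma}\psi_{y\sigma'}$ with finitely supported $\phi$ has charge 2.

\begin{theorem}\label{thm_main}
Assume (H1)--(H3). For any $\beta\in(0,\infty]$, any $\omega\in\cE_\beta$ and any local operator $O$ of non-zero charge,
\begin{equation}\label{eq_main}
\lim_{L\to\infty}\frac1{L^d}\sum_{z\in\Gamma_L}\big|\omega(O^*\tau_z(O))\big|=0.
\end{equation}
Moreover, every $\omega\in\cE_\beta$ is gauge invariant.
\end{theorem}

For $k\in\R^d$ set
$$O_{k,L}:=L^{-d}\sum_{z\in\Gamma_L}e^{-i\<k,z\>}\tau_z(O).$$
When a state on $\fA(\La_L)$ is applied, the terms not supported in $\La_L$ are omitted. If $O$ is a pair operator, the expectation of $|O_{k,L}|^2$ is the density of the pair condensate at momentum $k$.

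\begin{corollary}\label{cor_finite}
Let $\beta$ and $O$ be as in Theorem \ref{thm_main}. For any $\eps>0$ there are $\delta>0$ and $L_0\in\N$ such that
$$\sup_{k\in\R^d}\rho(|O_{k,L}|^2)\le\eps$$
for every $L\ge L_0$ and every state $\rho$ on $\fA(\La_L)$ with $F_L(\rho)\le F_L^{\min}+\delta L^d$.
\end{corollary}

\begin{remark}
The corollary applies to the Gibbs states and the ground states of $H_L+V$ for any self-adjoint $V$ with $\|V\|\le\delta L^d/2$. Thus there is no off-diagonal long-range order under any boundary condition. On the half-filled CuO lattice this settles the three pairing channels of \cite{K} for all $U_c,U_o>0$ and all $\beta\le\infty$. The operator $V$ may also contain a pairing source, a chemical potential or a next-nearest-neighbor hopping. The condensate density tends to zero with their strength.
\end{remark}

\begin{remark}\label{rem_doping}
For $\beta=\infty$ the corollary also applies to ground states with a fixed particle number $\mathcal N$, provided that the doping $|\mathcal N/|\La_L|-1|$ is small (Appendix \ref{app_doping}). Hence, whatever superconductivity the doped model has, its condensate density vanishes continuously at half filling.
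\end{remark}

\begin{remark}\label{rem_necessary}
The theorem fails if (H3) is weakened to $W\ge0$. Take the CuO lattice with $b=0$, $U_c\ge0$ and $U_o=0$. The four oxygen sites around a square support a zero mode of $t$, and this mode decouples from $H$. Choose a periodic family of disjoint squares, and put each of their modes in a superposition of the empty and the doubly occupied state. This gives a periodic ground state which is not gauge invariant. The sign of the interaction matters too, since the attractive model on this lattice does have long-range pairing order (\cite{SQ}, \cite{GKY}).
\end{remark}

\begin{remark}
Suppose that $t$ is real, $b=0$ and $W$ is diagonal. Then $H$ is invariant under the pseudospin group $SU(2)$ acting on the doublets $(\psi_{x\ua},\epsilon_x\psi_{x\da}^*)$ (\cite{YZ}). This group maps $\cE_\beta$ to itself and is the union of the conjugates of the gauge group. By the theorem it fixes every equilibrium state. One of its elements reverses $n_x-1$ and all charge currents. So charge density waves, staggered flux phases and loop currents are excluded as well.
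\end{remark}

\begin{remark}
The proof uses only the form \eqref{eq_H2} below, for a translation invariant, finite range Hermitian matrix $h$ with a connected graph. If $a_x,\tilde a_x$ are read as the two spin components, this class contains the attractive Hubbard model on any connected periodic lattice at any chemical potential. For real hopping we conclude that the spin $SU(2)$ symmetry of that model is unbroken in every periodic equilibrium state. In particular it has no magnetic, spin-nematic or triplet-pairing order.
\end{remark}

\section{Formulation}\label{sec_formulation}
\subsection{The partial particle--hole transformation}
Set $a_x:=\psi_{x\ua}$, $\tilde a_x:=\epsilon_x\psi_{x\da}^*$ and $N_x:=a_x^*a_x$. Let $\fB(X)$ be the algebra generated by $a_x,a_x^*$ $(x\in X)$. Let $A\mapsto\tilde A$ be the antilinear algebra homomorphism which sends $a_x,a_x^*$ to $\tilde a_x,\tilde a_x^*$. Then $n_x-1=N_x-\tilde N_x$. By (H2), up to a constant,
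\begin{equation}\label{eq_H2}
H=K+\tilde K+\frac12\sum_{x,y}W_{xy}(N_x-\tilde N_x)(N_y-\tilde N_y),\qquad
K:=\sum_{x,y}h_{xy}a_x^*a_y,
\end{equation}
where $h_{xy}:=t_{xy}+b_x\delta_{xy}$.

The torus $\T^2$ acts on $\fA$ by multiplying $a$ and $\tilde a$ by independent phases. We write $Y\mapsto Y^\vartheta$ $(\vartheta\in\T^2)$ for this action, and $d\vartheta$ for the normalized Haar measure. An operator fixed by the action is called \emph{neutral}. A \emph{neutral monomial} is a product of equally many $a$'s and $a^*$'s. Its norm is at most 1. Every local neutral operator is a linear combination of products $A\tilde B$ with neutral monomials $A,B$.

Let $\La\subset\bL$ be finite. We write $\Tr$ for the trace over the Fock space of both species on $\La$, and $\tr$ for that of one species. Then
\begin{equation}\label{eq_trace}
\Tr(A\tilde B)=\tr A\cdot\overline{\tr B}\qquad(A,B\in\fB(\La)).
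\end{equation}
In finite-volume formulas $H$ means the restriction of \eqref{eq_H2} to $\La$.

\subsection{Gaussian operators}
Let $\Gamma(g)\in\fB(\La)$ be the second quantization of an invertible matrix $g$ on $\ell^2(\La)$. Let $\cG_\La$ be the closure of the set of all multiples $c\,\Gamma(g)$, $c\in\C$. It is closed under multiplication and contains $c+c'N_x$ for all $c,c'\in\C$. For $x\neq y$ it contains $1+c\,a_x^*a_y$, and hence also $a_x^*a_y$. A neutral monomial is, up to a sign, zero or a product of operators $N_x$, $1-N_x$ and $a_x^*a_y$. Thus all neutral monomials belong to $\cG_\La$.

Let $\cC_\La$ be the closed convex cone generated by the operators $S\tilde S$ with $S\in\cG_\La$. It is closed under multiplication. Its elements are neutral, and they have non-negative trace by \eqref{eq_trace}.

Put $\sigma_x:=2N_x-1$ and
$$\cJ_x:=\{1,\ \sigma_x,\ 1+\sigma_x,\ 1-\sigma_x,\ 1+i\sigma_x,\ 1-i\sigma_x\}\subset\cG_\La.$$
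The six operators $J\tilde J$ $(J\in\cJ_x)$ span the space with the basis $1,N_x,\tilde N_x,N_x\tilde N_x$. Their sum is $5+5\sigma_x\tilde\sigma_x$. Since $2(N_x-\tilde N_x)^2=1-\sigma_x\tilde\sigma_x$, we can write, with $u:=w/20$,
\begin{equation}\label{eq_split}
H=H'-u\sum_{x\in\La}\sum_{J\in\cJ_x}J\tilde J .
\end{equation}
Here $H'$ is, up to a constant, the operator \eqref{eq_H2} with $W-w$ in place of $W$.

\begin{lemma}\label{lem_cone}
$e^{-sH'}\in\cC_\La$ and $e^{-sH}\in\cC_\La$ for all $s\ge0$.
\end{lemma}
\begin{proof}
We have $e^{-s(K+\tilde K)}=S\tilde S$ with $S=\Gamma(e^{-sh})$. Let $\phi$ be a centered real Gaussian vector whose covariance is the restriction of $s(W-w)\ge0$ to $\La$. The exponential of the interaction part of $-sH'$ is the expectation of $e^{i\sum_x\phi_x(N_x-\tilde N_x)}$. This integrand is $S\tilde S$ with $S=\Gamma(e^{i\phi})$. The Trotter formula gives the first claim. The second follows in the same way.
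\end{proof}

\subsection{Insertions and the auxiliary field}\label{subsec_insertions}
In this subsection $\beta<\infty$ and $Z:=\Tr e^{-\beta H}$. A \emph{word} is a finite list
$$v=(s_1,A_1,B_1;\ \dots;\ s_r,A_r,B_r),$$
where $s_1\ge\dots\ge s_r$ are times and $A_j,B_j$ are neutral monomials. If the times lie in $[0,\beta]$ and the monomials in $\fB(\La)$, set
$$Z[v]:=\Tr\big(e^{-(\beta-s_1)H}A_1\tilde B_1e^{-(s_1-s_2)H}\cdots A_r\tilde B_re^{-s_rH}\big).$$

An \emph{insertion} $I$ is a finite complex measure on the words of some bounded length. We write $\|I\|$ for its total variation and put $Z[I]:=\int Z[v]\,dI(v)$. The empty word is denoted by 1. Insertions are multiplied by merging their words in time order, and the order of the factors is kept at equal times. Then $\|II'\|\le\|I\|\|I'\|$. H\"older's inequality for traces gives
\begin{equation}\label{eq_holder}
|Z[I]|\le\|I\|\,Z.
\end{equation}
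For a local neutral operator $Y$ we fix an expansion in products $A\tilde B$. We write $Y(s)$ for the insertion which places this expansion at time $s$.

A \emph{cell} is a set $C=X\times[s,s']$ with $X\subset\bL$ finite. An insertion is \emph{located in} $C$ if all its times lie in $[s,s']$ and all its monomials in $\fB(X)$. It \emph{avoids} $C$ if each entry of its words has a time outside $[s,s']$ or a support disjoint from $X$. For $I,I'$ located in $C$ we write $I\equiv I'$ \emph{in} $C$ if
$$Z[II'']=Z[I'I'']$$
whenever $C\subset\La\times[0,\beta]$ and $I''$ avoids $C$. Such a relation stays valid in any larger cell. Relations in disjoint cells can be multiplied.

The basic relation is the equation of motion. Let $X$ contain the support of $Y$ and of every term of $H$ that meets it. Then
\begin{equation}\label{eq_motion}
Y(s')-Y(s)\equiv\int_s^{s'}[H,Y](r)\,dr\qquad\text{in }X\times[s,s'].
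\end{equation}
Indeed, let $v$ be a word which avoids the cell. The function $r\mapsto Z[Y(r)v]$ is continuous, because $Y$ commutes with the operators that it passes. It is piecewise differentiable with derivative $Z[[H,Y](r)\,v]$. All relations used below follow from this computation, so they hold equally for all translates in space and time.

We now expand in the second term of \eqref{eq_split}. Expansions of this kind are used in continuous-time Monte Carlo methods (\cite{RHJ}). A \emph{point} is a triple $p=(x,J,s)$ with $x\in\La$, $J\in\cJ_x$ and $s\in[0,\beta]$. Let $dp$ be the product of counting measure and Lebesgue measure. The \emph{auxiliary field} $\pi$ is a finite set of points, with the measure $d\pi:=\sum_{r\ge0}\frac{u^r}{r!}dp_1\cdots dp_r$. Define $Z_\pi[I]$ like $Z[I]$, but with $H'$ in place of $H$ and with $J\tilde J$ inserted at time $s$ for each $(x,J,s)\in\pi$. The Dyson series reads
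\begin{equation}\label{eq_dyson}
Z[I]=\int d\pi\,Z_\pi[I].
\end{equation}

An insertion is called \emph{positive} if it is a non-negative measure on words with $A_j=B_j$ for all $j$. For a word $v$, let $v'$ be obtained by replacing each $B_j$ by $A_j$, and $v''$ by replacing each $A_j$ by $B_j$. For an insertion $I$, let $I^\sharp$ be the sum of the images of the measure $|I|$ under these two maps. It is positive, it is located in the same cell as $I$, and $\|I^\sharp\|=2\|I\|$.

\begin{lemma}\label{lem_domination}
Let $P$ be a positive insertion and let $\pi$ be arbitrary.
\begin{enumerate}[(i)]
\item $Z_\pi[P]\ge0$. For any $s$ there is $\bS\in\cC_\La$ such that $Z_\pi[Y(s)P]=\Tr(Y\bS)$ for all neutral $Y\in\fA(\La)$.
\item $|Z_\pi[I_1\cdots I_rP]|\le Z_\pi[I_1^\sharp\cdots I_r^\sharp P]$ for any insertions $I_1,\dots,I_r$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) follows from Lemma \ref{lem_cone} and the cyclicity of the trace, since all factors other than $Y$ lie in $\cC_\La$.

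For (ii), write $Z_\pi[v]=\Tr(\bS_0A_1\tilde B_1\bS_1\cdots A_m\tilde B_m\bS_m)$ with $\bS_j\in\cC_\La$. If $\bS_j=S_j\tilde S_j$ for all $j$, then by \eqref{eq_trace} this equals
$$\tr(S_0A_1S_1\cdots A_mS_m)\,\overline{\tr(S_0B_1S_1\cdots B_mS_m)}.$$
By multilinearity and continuity we get $|Z_\pi[v]|\le\frac12(Z_\pi[v']+Z_\pi[v''])$ in general. Apply this to the merged words and integrate. The product $I_1^\sharp\cdots I_r^\sharp P$ contains the two resulting terms, and its other terms are non-negative by (i).
\end{proof}

A \emph{field polynomial} in a cell $C$ is a finite sum of functions of the form
$$f(\pi)=\sum_{p_1,\dots,p_r\in\pi\text{ distinct}}\chi(p_1,\dots,p_r)\qquad(r\ge0).$$
Here $\chi$ is bounded and measurable, and vanishes unless all its arguments lie in $C$. Field polynomials in $C$ form an algebra which is closed under complex conjugation. To the function $f$ above we associate the insertion
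$$[f]:=u^r\int dp_1\cdots dp_r\,\chi(p_1,\dots,p_r)\prod_{j=1}^r(J_j\tilde J_j)(s_j),$$
where $p_j=(x_j,J_j,s_j)$. It is located in $C$. We extend this definition to sums. Separating the $r$ chosen points from the others in \eqref{eq_dyson} gives
\begin{equation}\label{eq_mecke}
Z[[f]\,I]=\int d\pi\,f(\pi)Z_\pi[I]
\end{equation}
for every insertion $I$. For field polynomials in disjoint cells we have $[f_1f_2]=[f_1][f_2]$.

\section{Preliminaries}\label{sec_prelim}
\subsection{An inequality for Gaussian operators}\label{subsec_slater}
Fix a finite ordered set $X\subset\bL$. For a pair $\mu=(X',X'')$ of subsets of $X$ define
$$A_\mu:=\prod_{x\in X'}a_x^*\prod_{y\in X''}a_y,\qquad|\mu|:=|X'|+|X''|,\qquad q(\mu):=|X''|-|X'|,$$
with both products in increasing order. The operators $A_\mu\tilde A_\nu$ form a basis of $\fA(X)$, and $A_\mu\tilde A_\nu$ has charge $q(\mu)-q(\nu)$. If $|\mu|$ and $|\nu|$ have the same parity $p\in\{0,1\}$, set
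$$O_{\mu\nu}:=i^pA_\mu\tilde A_\nu.$$
Let $\mu^*:=(X'',X')$. Then $O_{\mu\nu}^*=\pm O_{\mu^*\nu^*}$, and the sign is $+$ if $\mu=\nu$. Hence
$$R:=\sum_\mu\kappa^{2|\mu|}O_{\mu\mu}$$
is self-adjoint for $\kappa>0$. The term with $|\mu|=0$ is the identity. We fix $\kappa$ so small that
\begin{equation}\label{eq_R}
\tfrac12\le R\le\tfrac32 .
\end{equation}

\begin{lemma}\label{lem_slater}
Let $O=O_{\mu\nu}$ with $q(\mu)\ne q(\nu)$. There is a constant $c_0$, depending only on $X$ and $\kappa$, with the following property. Let $n\ge2$, and let $X+z_1,\dots,X+z_n$ be disjoint subsets of a finite set $\La$. Put $O_j:=\tau_{z_j}(O)$ and $R_j:=\tau_{z_j}(R)$. Then for all $\bS\in\cC_\La$,
\begin{equation}\label{eq_slater}
\sum_{j\ne l}\Big|\Tr\Big(O_j^*O_l\prod_{m\ne j,l}R_m\cdot\bS\Big)\Big|\le c_0\,n\Tr\Big(\prod_{m=1}^nR_m\cdot\bS\Big).
\end{equation}
\end{lemma}
\begin{proof}
The left side is convex and positively homogeneous in $\bS$, and the right side is linear. So it suffices to treat $\bS=S\tilde S$ with $S=\Gamma(g)$ and $1+g$ invertible. Set $\ell(A):=\tr(AS)$. Then $\ell(1)=\det(1+g)\neq0$, and $\ell$ vanishes on monomials which are not neutral. By Wick's theorem there is a matrix $G$ such that
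\begin{equation}\label{eq_wick}
\ell(a_{x_1}^*\cdots a_{x_r}^*a_{y_r}\cdots a_{y_1})=\ell(1)\det(G(x_j,y_l))_{1\le j,l\le r}.
\end{equation}

For $\boldsymbol\mu=(\mu_1,\dots,\mu_n)$ let $A_{\boldsymbol\mu}:=\tau_{z_1}(A_{\mu_1})\cdots\tau_{z_n}(A_{\mu_n})$ and $|\boldsymbol\mu|:=\sum_j|\mu_j|$. We claim that
\begin{equation}\label{eq_product}
\Tr\Big(\prod_{j=1}^n\tau_{z_j}(O_{\mu_j\nu_j})\cdot S\tilde S\Big)=\ell(A_{\boldsymbol\mu})\,\overline{\ell(A_{\boldsymbol\nu})}.
\end{equation}
Suppose that $r$ of the $|\mu_j|$ are odd. Moving all operators $\tilde A$ to the right shows that the product on the left is $i^r(-1)^{r(r-1)/2}A_{\boldsymbol\mu}\tilde A_{\boldsymbol\nu}$. For even $r$ the prefactor is 1, and \eqref{eq_product} follows from \eqref{eq_trace}. For odd $r$ both sides vanish.

Now introduce a second fermionic Fock space, with a vacuum $\Omega$ and two modes $\alpha_x,\gamma_x$ for each $x\in\bigcup_j(X+z_j)$. Let $e_{\boldsymbol\mu}$ be the vector obtained from the ordered product $A_{\boldsymbol\mu}$ by replacing $a_x^*$ by $\alpha_x^*$ and $a_x$ by $\gamma_x^*$, and applying the result to $\Omega$. These vectors form an orthonormal basis. Bringing $A_{\boldsymbol\mu}$ to normal order only exchanges anticommuting operators, so it produces the same sign as in $e_{\boldsymbol\mu}$. Therefore \eqref{eq_wick} gives
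$$\Psi:=\sum_{\boldsymbol\mu}\kappa^{|\boldsymbol\mu|}\ell(A_{\boldsymbol\mu})\,e_{\boldsymbol\mu}
=\ell(1)\exp\Big(\kappa^2\sum_{x,y}G(x,y)\alpha_x^*\gamma_y^*\Big)\Omega .$$
By the singular value decomposition of $G$, this is a BCS product vector. Hence $\<\cdot\>:=\<\Psi,\cdot\,\Psi\>/\|\Psi\|^2$ is a quasi-free state. Moreover $\Psi$ is annihilated by $D:=\sum_x(\gamma_x^*\gamma_x-\alpha_x^*\alpha_x)$.

Let $T_l$ be the operator which changes the $l$-th index of $e_{\boldsymbol\mu}$ from $\mu$ to $\nu$, and gives zero if that index is not $\mu$. Let $T_j'$ act in the same way on the $j$-th index, changing $\mu^*$ to $\nu^*$. Since $|\mu|$ and $|\nu|$ have the same parity, $T_l$ is an even polynomial in the fermion operators over $X+z_l$. The same holds for $T_j'$ over $X+z_j$. By \eqref{eq_product},
\begin{align*}
\Tr\Big(\prod_mR_m\cdot S\tilde S\Big)&=\|\Psi\|^2,\\
\Big|\Tr\Big(O_j^*O_l\prod_{m\ne j,l}R_m\cdot S\tilde S\Big)\Big|&=\kappa^{-2|\mu|-2|\nu|}\,\|\Psi\|^2\,|\<T_j'T_l\>|.
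\end{align*}

The operator $T_l$ changes $D$ by $q(\nu)-q(\mu)\ne0$, so $\<T_l\>=0$. Expand $\<T_j'T_l\>$ by Wick's theorem. The terms with no contraction between the two sets add up to $\<T_j'\>\<T_l\>=0$. Every other term has at least two such contractions, because both polynomials are even. Every contraction has modulus at most 1. Let $\Xi_j$ be the set of the $4|X|$ creation and annihilation operators over $X+z_j$. We obtain
$$|\<T_j'T_l\>|\le c\sum_{\xi\in\Xi_j}\sum_{\xi'\in\Xi_l}|\<\xi\xi'\>|^2,$$
where $c$ depends only on $|X|$.

For a linear combination $B=\sum c_{\xi'}\xi'$ of creation and annihilation operators we have $B^*B\le B^*B+BB^*=\sum|c_{\xi'}|^2$. Thus $|\<\xi B\>|^2\le\sum|c_{\xi'}|^2$, and by duality $\sum_{\xi'}|\<\xi\xi'\>|^2\le1$ for each $\xi$. Hence $\sum_{l\ne j}|\<T_j'T_l\>|\le4c|X|$. Summing over $j$ proves \eqref{eq_slater}.
\end{proof}

\subsection{Local observables as functions of the auxiliary field}
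The next lemma is the only place where $w>0$ and the connectedness of the lattice are needed.

\begin{lemma}\label{lem_representation}
Let $Y$ be a local neutral operator and let $\eta,s>0$. There are a finite set $X$, a field polynomial $f$ in $C:=X\times[0,s]$ and an insertion $E$ located in $C$ such that
$$Y(0)\equiv[f]+E\quad\text{in }C,\qquad\|E\|\le\eta.$$
The objects $X,f,E$ do not depend on $\La$ or $\beta$.
\end{lemma}
\begin{proof}
Let $\cA$ be the set of local neutral operators for which the claim holds for all $\eta,s>0$. It is a linear space. We enlarge $X$ whenever necessary. Below $0<\theta<s/2$, and $O(\theta)$ denotes an insertion located in $C$ whose norm is at most $\theta$ times a constant depending only on the operators involved. Averaging \eqref{eq_motion} gives, for any local neutral $Y$,
\begin{equation}\label{eq_average}
Y(0)\equiv\frac1\theta\int_0^\theta Y(r)\,dr+O(\theta).
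\end{equation}

\emph{Step 1: $1,N_x,\tilde N_x\in\cA$.} Each of these operators is a linear combination of the $J\tilde J$, $J\in\cJ_x$. As $u>0$, the integral in \eqref{eq_average} is then equivalent to $[f]$ for a field polynomial $f$ of degree one. Take $\theta$ small.

\emph{Step 2: if $Y\in\cA$, then $[H,Y]\in\cA$.} By \eqref{eq_average} and \eqref{eq_motion},
$$[H,Y](0)\equiv\theta^{-1}\big(Y(\theta)-Y(0)\big)+O(\theta).$$
Choose $\theta$ so that the last term has norm at most $\eta/3$. Then approximate $Y(\theta)$ and $Y(0)$ within the time interval $[0,2\theta]$, each with an error of norm at most $\eta\theta/3$.

\emph{Step 3: if $Y_1,Y_2\in\cA$, then $Y_1Y_2\in\cA$.} Moving $Y_1$ to a later time, as in the proof of \eqref{eq_motion}, gives
$$(Y_1Y_2)(0)\equiv Y_1(\theta)Y_2(0)-\int_0^\theta[H,Y_1](r)\,Y_2(0)\,dr=Y_1(\theta)Y_2(0)+O(\theta).$$
Choose $\theta$ so that the last term has norm at most $\eta/3$. Next write $Y_1(\theta)\equiv[f_1]+E_1$ in a cell with the time interval $[\theta,2\theta]$, where $\|E_1\|\,\|Y_2(0)\|\le\eta/3$. After that, write $Y_2(0)\equiv[f_2]+E_2$ in a cell with the time interval $[0,\theta/2]$, where $\|[f_1]\|\,\|E_2\|\le\eta/3$. The two cells are disjoint, so
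$$Y_1(\theta)Y_2(0)\equiv[f_1f_2]+[f_1]E_2+E_1Y_2(0).$$
The total error has norm at most $\eta$.

\emph{Step 4: $\cA$ contains all local neutral operators.} We have
$$[H,N_x]=\sum_{y\neq x}\big(h_{yx}a_y^*a_x-h_{xy}a_x^*a_y\big).$$
Hence, for $y\ne x$,
$$N_y(1-N_x)\,[H,N_x]\,(1-N_y)=h_{yx}a_y^*a_x .$$
By Steps 1--3, $a_y^*a_x\in\cA$ for every edge $\{x,y\}$ of the graph. For distinct $x,y,z$ we have $[a_x^*a_y,a_y^*a_z]=a_x^*a_z$. Since the graph is connected, $a_x^*a_y\in\cA$ for all $x,y$. The same argument applies to $\tilde a_x^*\tilde a_y$. These operators and 1 generate the algebra of local neutral operators.
\end{proof}

\section{Positivity in every equilibrium state}\label{sec_proof}
\subsection{An estimate on the free energy}
By Lemma \ref{lem_cone}, a linear inequality that is valid on the cones $\cC_\La$ holds in the finite-volume Gibbs states. These states may converge to a mixture of several phases, and may miss other phases altogether. We now show that the inequality holds in each phase.

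\begin{proposition}\label{prop_transfer}
Let $Q$ be a self-adjoint local neutral operator. Assume that
\begin{equation}\label{eq_polar}
\re\Tr(Q\bS)\le0
\end{equation}
for all finite $\La$ containing the support of $Q$ and all $\bS\in\cC_\La$. Then $\omega(Q)\le0$ for all $\beta\in(0,\infty]$ and all $\omega\in\cE_\beta$.
\end{proposition}
\begin{proof}
If $\beta<\infty$, set $\beta_0:=\beta$ and $r:=1$. If $\beta=\infty$, set $\beta_0:=1$ and let $r$ be a power of 2. We use the notation of Subsection \ref{subsec_insertions} with $\La=\La_L$ and with the finite inverse temperature $r\beta_0$.

Fix $\eta>0$. By Lemma \ref{lem_representation} we have $Q(0)\equiv[f]+E$ in a cell $X\times[0,\beta_0/2]$, with $\|E\|\le\eta$. Choose $\ell_0\in\N$ so that the sets $X+z$, $z\in\ell_0\Z^d$, are disjoint. Let $\mathcal Z$ be the set of those $z\in\ell_0\Z^d$ for which $X+z\subset\La_L$, and put $M:=|\mathcal Z|$. Then $L^{-d}M\to\ell_0^{-d}$ as $L\to\infty$.

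Translate the cell by $z\in\mathcal Z$ in space and by $0,\beta_0,\dots,(r-1)\beta_0$ in time. This gives $rM$ disjoint cells $C_j$. Let $Q_j,f_j,E_j$ be the corresponding translates of $Q(0),f,E$. For $\la>0$ with $\la\|Q\|\le1/2$ define
$$Z_\la:=Z\Big[\prod_j(1+\la Q_j)\Big]=\Tr\big((e^{-\beta_0H_L}e^{V})^r\big),\qquad
V:=\sum_{z\in\mathcal Z}\log(1+\la\tau_z(Q)).$$
We bound $Z_\la$ from above in two steps, and then from below.

\emph{Step 1: passage to non-negative weights.} Replace $Q_j$ by $[f_j]+E_j$, one cell after another, and use \eqref{eq_mecke}. This gives
$$Z_\la=\sum_{\mathcal S}\la^{|\mathcal S|}\int d\pi\prod_{j\notin\mathcal S}\big(1+\la f_j(\pi)\big)\,Z_\pi\Big[\prod_{j\in\mathcal S}E_j\Big],$$
where $\mathcal S$ runs over all sets of cells. For any $y\in\C$ we have $|1+y|\le1+\re y+\frac12|y|^2$. Hence
$$|1+\la f_j|\le g_j:=1+\la\re f_j+\tfrac12\la^2|f_j|^2 .$$
The function $g_j$ is a non-negative field polynomial in $C_j$. By Lemma \ref{lem_domination} (ii) and \eqref{eq_mecke},
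\begin{equation}\label{eq_step1}
Z_\la\le Z\Big[\prod_j\big([g_j]+\la E_j^\sharp\big)\Big].
\end{equation}

\emph{Step 2: removal of the linear terms.} Call an insertion \emph{admissible} for $C_j$ if it has the form $[g]+P$, where $g\ge0$ is a field polynomial in $C_j$ and $P$ is a positive insertion located in $C_j$. Fix $j$, and let $I_l$ be admissible for $C_l$ for each $l\ne j$. For insertions $I$ located in $C_j$ define
$$\cL(I):=Z\Big[I\prod_{l\ne j}I_l\Big].$$
By \eqref{eq_mecke}, $\cL(I)$ is a finite sum of terms $\int d\pi\,g(\pi)Z_\pi[IP]$, in which $g\ge0$ and $P$ is positive. Lemma \ref{lem_domination} and \eqref{eq_polar} therefore give
$$\cL([\re f_j])=\re\cL([f_j]),\qquad|\cL(E_j)|\le\cL(E_j^\sharp),\qquad\re\cL(Q_j)\le0.$$
The product of the $I_l$ avoids $C_j$, so $\cL(Q_j)=\cL([f_j])+\cL(E_j)$. Consequently
$$\cL([\re f_j])=\re\cL(Q_j)-\re\cL(E_j)\le\cL(E_j^\sharp).$$
It follows that
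$$\cL\big([g_j]+\la E_j^\sharp\big)\le\cL\big(1+\tfrac12\la^2[|f_j|^2]+2\la E_j^\sharp\big).$$
The insertion on the right is again admissible for $C_j$. So we can make this replacement in \eqref{eq_step1} for all cells in turn. Then \eqref{eq_holder} gives
\begin{equation}\label{eq_upper}
Z_\la\le Z\cdot\big(1+c_\eta\la^2+4\la\eta\big)^{rM},\qquad c_\eta:=\tfrac12\big\|[|f|^2]\big\|.
\end{equation}
The constant $c_\eta$ does not depend on $\la$, $L$ or $r$.

\emph{Step 3: the lower bound.} Since $r$ is a power of 2, the Golden--Thompson inequality in the form of \cite{G} gives $Z_\la\ge\Tr e^{-r\beta_0H_L+rV}$. Let $\omega_L$ be the restriction of $\omega$ to $\fA(\La_L)$. We use it as a trial state in the Gibbs variational principle. Since $\log(1+y)\ge y-y^2$ for $|y|\le1/2$, and $\omega$ is translation invariant,
\begin{equation}\label{eq_lower}
\log Z_\la\ge-r\beta_0\,\omega(H_L)+S(\omega_L)+rM\big(\la\,\omega(Q)-\la^2\|Q\|^2\big).
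\end{equation}

Combine \eqref{eq_upper} with \eqref{eq_lower} and divide by $r$. If $\beta=\infty$, let $r\to\infty$ at fixed $L$. In both cases we obtain
$$M\big(\la\,\omega(Q)-4\la\eta-(c_\eta+\|Q\|^2)\la^2\big)\le\beta_0\big(F_L(\omega)-F_L^{\min}\big).$$
The right side is $o(L^d)$, because $\omega\in\cE_\beta$. Letting $L\to\infty$ gives
$$\omega(Q)\le4\eta+(c_\eta+\|Q\|^2)\la.$$
Now let $\la\to0$ and then $\eta\to0$.
\end{proof}

\begin{remark}
The operators $Q=\pm(N_x-\tilde N_x)$ satisfy \eqref{eq_polar} by \eqref{eq_trace}. Hence $\omega(n_x)=1$ for all $\omega\in\cE_\beta$, so every equilibrium state of \eqref{eq_H} is indeed half filled.
\end{remark}

\subsection{Proof of the main results}
\begin{proof}[Proof of Theorem \ref{thm_main}]
For a translation invariant state $\omega$, the function $z\mapsto\omega(O^*\tau_z(O))$ is positive definite. So it equals $\int e^{i\<p,z\>}d\mathfrak m(p)$ for a finite measure $\mathfrak m$ on $(\R/2\pi\Z)^d$. We have
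$$\omega(|O_{k,L}|^2)=\int\Big|L^{-d}\sum_{z\in\Gamma_L}e^{i\<p-k,z\>}\Big|^2d\mathfrak m(p).$$
Therefore the mass of $\mathfrak m$ at $k$ is
\begin{equation}\label{eq_mass}
m(\omega,O,k):=\lim_{L\to\infty}\omega(|O_{k,L}|^2)=\inf_L\omega(|O_{k,L}|^2).
\end{equation}
We shall prove that
\begin{equation}\label{eq_goal}
m(\omega,O,k)=0\qquad(\omega\in\cE_\beta,\ k\in\R^d).
\end{equation}
Then $\mathfrak m$ has no atoms. By Wiener's theorem the average of $|\omega(O^*\tau_z(O))|^2$ over $\Gamma_L$ tends to zero, which gives \eqref{eq_main}. Also $|\omega(O)|^2\le m(\omega,O,0)=0$ for every charged local $O$, which gives the gauge invariance.

We first make two reductions. If $O$ has odd charge, it anticommutes with its distant translates and their adjoints. Then
$$|O_{k,L}|^2\le O_{k,L}^*O_{k,L}+O_{k,L}O_{k,L}^*,$$
and the right side has norm $O(L^{-d})$. So \eqref{eq_goal} holds in this case. Since $m(\omega,\cdot,k)^{1/2}$ is a seminorm, it remains to treat $O=O_{\mu\nu}$ with $q(\mu)\ne q(\nu)$, as in Subsection \ref{subsec_slater}.

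Next, by \eqref{eq_mass} the function $\omega\mapsto m(\omega,O,k)$ is affine and upper semicontinuous. By Bauer's maximum principle it attains its maximum over $\cE_\beta$ at an extreme point. So we may assume that $\omega$ satisfies \eqref{eq_ergodic}.

Fix $n\ge2$. For $z_1,\dots,z_n$ such that the sets $X+z_j$ are disjoint, define
$$Q_0:=\sum_{j\ne l}e^{i\<k,z_j-z_l\>}O_j^*O_l\prod_{m\ne j,l}R_m-c_0n\prod_{m=1}^nR_m,\qquad
Q:=\int_{\T^2}Q_0^\vartheta\,d\vartheta .$$
The operator $Q$ is self-adjoint, local and neutral. Every $\bS\in\cC_\La$ is neutral, so $\Tr(Q\bS)=\Tr(Q_0\bS)$. By Lemma \ref{lem_slater}, $Q$ satisfies \eqref{eq_polar}. Proposition \ref{prop_transfer} gives $\omega(Q)\le0$.

The group $\T^2$ multiplies $O$ by a phase, so it leaves $O_j^*O_l$ invariant. We average the inequality $\omega(Q)\le0$ over $z_1,\dots,z_n\in\Gamma_L$. The fraction of choices for which two of the sets $X+z_j$ intersect is $O(L^{-d})$. With $R_L^\vartheta:=L^{-d}\sum_{z\in\Gamma_L}\tau_z(R^\vartheta)$ we obtain
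$$n(n-1)\int\omega\big(|O_{k,L}|^2(R_L^\vartheta)^{n-2}\big)d\vartheta\le c_0n\int\omega\big((R_L^\vartheta)^n\big)d\vartheta+O(L^{-d}),$$
where the real part is understood on the left. By \eqref{eq_ergodic}, the factors $R_L^\vartheta$ can be replaced by $\omega(R^\vartheta)$, one at a time from the right, as $L\to\infty$. Dominated convergence then gives
$$(n-1)\,m(\omega,O,k)\int\omega(R^\vartheta)^{n-2}d\vartheta\le c_0\int\omega(R^\vartheta)^nd\vartheta .$$
By \eqref{eq_R} we have $\frac12\le\omega(R^\vartheta)\le\frac32$ for all $\vartheta$. Hence
$$m(\omega,O,k)\le\frac{9c_0}{4(n-1)}.$$
The constant $c_0$ does not depend on $n$, so \eqref{eq_goal} follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_finite}]
Suppose that the claim fails for some $\eps>0$. Then there are $L_j\to\infty$, momenta $k_j\to k$ and states $\rho_j$ on $\fA(\La_{L_j})$ such that
$$L_j^{-d}\big(F_{L_j}(\rho_j)-F_{L_j}^{\min}\big)\to0,\qquad\rho_j(|O_{k_j,L_j}|^2)>\eps .$$
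We may assume that $\rho_j$ is even. Indeed, averaging over the parity automorphism preserves the energy and the expectation above, and does not decrease the entropy.

Take the product of the translates of $\rho_j$ by $L_j\Z^d$, and average it over translations. This gives a translation invariant state $\omega_j$ with
$$\varphi(\omega_j)\le L_j^{-d}F_{L_j}(\rho_j)+O(L_j^{-1}).$$
Along a subsequence $\omega_j$ converges to a state $\omega$. By lower semicontinuity, $\omega\in\cE_\beta$.

Fix $L$. Up to an error of norm $o(1)$ as $j\to\infty$, the operator $O_{k_j,L_j}$ is the average of $e^{-i\<k_j,z\>}\tau_z(O_{k_j,L})$ over the translates supported in $\La_{L_j}$. The Cauchy--Schwarz inequality gives
$$\eps\le\omega_j(|O_{k_j,L}|^2)+o(1).$$
Thus $\omega(|O_{k,L}|^2)\ge\eps$ for every $L$. This contradicts \eqref{eq_goal}.
\end{proof}

\appendix
\section{Ground states near half filling}\label{app_doping}
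Here we justify Remark \ref{rem_doping}. Let $\La=\La_L$, and let $e(\mathcal N)$ be the lowest energy of $H_L$ in the sector with $\mathcal N$ electrons. We show that there is a constant $c$, independent of $L$, such that
\begin{equation}\label{eq_lipschitz}
e(\mathcal N)\le\min_{\mathcal N'}e(\mathcal N')+c\,\big|\mathcal N-|\La|\big|
\qquad\big(\tfrac12|\La|\le\mathcal N\le\tfrac32|\La|\big).
\end{equation}

The operator $e^{i\theta\sum_x(n_x-1)}=e^{i\theta\sum_x(N_x-\tilde N_x)}$ belongs to $\cC_\La$. By Lemma \ref{lem_cone}, the function
$$\theta\mapsto\Tr\big(e^{i\theta\sum_x(n_x-1)}e^{-\beta H_L}\big)$$
is non-negative. Its Fourier coefficients are the canonical partition functions, and the zeroth coefficient of a non-negative function is the largest. Letting $\beta\to\infty$ shows that $e(|\La|)=\min_{\mathcal N'}e(\mathcal N')$.

Let $\Phi$ be a normalized ground state with $\mathcal N$ electrons. Then $\sum_{x,\sigma}\|\psi_{x\sigma}\Phi\|^2=\mathcal N$, and
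$$\sum_{x,\sigma}\<\psi_{x\sigma}\Phi,H_L\psi_{x\sigma}\Phi\>
=\mathcal N e(\mathcal N)+\sum_{x,\sigma}\<\Phi,\psi_{x\sigma}^*[H_L,\psi_{x\sigma}]\Phi\>
\le\mathcal Ne(\mathcal N)+c'|\La|.$$
Hence $e(\mathcal N-1)\le e(\mathcal N)+c'|\La|/\mathcal N$. Using $\psi_{x\sigma}^*$ instead gives $e(\mathcal N+1)\le e(\mathcal N)+c'|\La|/(2|\La|-\mathcal N)$. Iterating from $\mathcal N=|\La|$ proves \eqref{eq_lipschitz}.

If $V$ conserves the particle number, a ground state of $H_L+V$ with $\mathcal N$ electrons has $H_L$-energy at most $e(\mathcal N)+2\|V\|$. So it satisfies the hypothesis of Corollary \ref{cor_finite} with $\beta=\infty$ as soon as the doping and $L^{-d}\|V\|$ are small.

\section*{Notation}
\begin{tabular}{l|l|l}
Notation & Description & Reference\\\hline
$\cE_\beta$ & translation invariant equilibrium states & Subsection \ref{subsec_model}\\
$O_{k,L}$ & Fourier average of a local operator & Subsection \ref{subsec_main}\\
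$a_x,\ \tilde a_x$ & fermions after the particle--hole map & Section \ref{sec_formulation}\\
$\cG_\La,\ \cC_\La$ & Gaussian semigroup and its positive cone & Section \ref{sec_formulation}\\
$Z[I],\ Z_\pi[I]$ & partition functions with an insertion & Subsection \ref{subsec_insertions}\\
$I^\sharp$ & positive insertion dominating $I$ & Subsection \ref{subsec_insertions}\\
$[f]$ & insertion of a field polynomial & Subsection \ref{subsec_insertions}\\
$O_{\mu\nu},\ R$ & local basis operators and weight & Subsection \ref{subsec_slater}
\end{tabular}

\end{document}
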